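\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Higher order embeddings and Mukai's conjecture]{Higher order embeddings, syzygies of adjoint bundles and Mukai's conjecture for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
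We obtain Property $N_p$ for adjoint bundles on a smooth complex projective surface from $(p+1)$-very ampleness. It follows that $2K+(p+7)A$ satisfies $N_p$ for every ample line bundle $A$ on every such surface, and that $2K+(p+4)A$ does so if $A^2\geq 2$ and $p\geq 1$. We also prove Mukai's conjecture for all $p\geq 1$ when $A^2\geq 2$ and $A-K$ is nef.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to find bounds for the syzygies of adjoint line bundles which are valid on all smooth projective surfaces, require nothing of the polarization beyond ampleness, and grow with $p$ at the rate predicted by Mukai.

Let $L$ be an ample line bundle on a smooth complex projective variety $X$. Regard $R=\bigoplus_{q\geq 0}H^0(X,qL)$ as a module over $S=\Sym H^0(X,L)$. One says that $L$ satisfies {\bf Property $N_p$} if
$$\Tor_a^S(R,\CC)_{a+q}=0\quad\mbox{for all } 0\leq a\leq p \mbox{ and } q\geq 2.$$
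Thus $N_0$ means that $L$ embeds $X$ as a projectively normal variety, $N_1$ means that moreover the ideal of $X$ is generated by quadrics, $N_2$ means that the relations among these quadrics are generated by linear ones, and so on. M. Green \cite{Gr} proved that a line bundle of degree at least $2g+1+p$ on a curve of genus $g$ satisfies $N_p$. If $A$ is an ample line bundle on a surface with canonical class $K$, then $K+4A$ is very ample by a theorem of I. Reider \cite{Re}. {\em Mukai's conjecture} (see \cite{EL1}) asserts that $K+(p+4)A$ satisfies $N_p$. The basic general result is due to L. Ein and R. Lazarsfeld. For surfaces it reads as follows.

\begin{theorem}[\cite{EL1}]\label{EL}
If $A$ is very ample and $N$ is nef, then $K+(p+3)A+N$ satisfies $N_p$.
\end{theorem}

P. Bangere and J. Lacini \cite{BL} proved a result of this kind for $A$ ample and base point free. When $A$ is only ample, one can apply Theorem \ref{EL} to $K+4A$ and obtain $N_p$ for $(p+4)K+(4p+12)A$. Here the coefficient of $K$ grows with $p$. Better bounds have been found for particular classes of surfaces, for example by D. Butler \cite{Bu} for ruled surfaces, by F. J. Gallego and B. P. Purnaprajna \cite{GP} for Enriques and bielliptic surfaces and certain surfaces of general type, by G. Pareschi \cite{Pa} for abelian varieties, and by D. Agostini, A. K\"uronya and V. Lozovanu \cite{AKL} for K3 surfaces. We show that on every surface two copies of $K$ are enough.

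\begin{theorem}\label{twoK}
Let $X$ be a smooth complex projective surface, $A$ an ample line bundle, $N$ a nef line bundle and $p\geq 0$.
\begin{enumerate}
\item The line bundle $2K+(p+7)A+N$ satisfies $N_p$.
\item If $K\cdot A>0$, then $2K+(p+5)A+N$ satisfies $N_p$.
\item If $A^2\geq 2$, then $2K+(p+4)A+N$ satisfies $N_p$ provided that it is ample. Ampleness is automatic for $p\geq 1$.
\end{enumerate}
\end{theorem}

This falls short of Mukai's conjecture, which has $K$ in place of $2K$, and we do not prove the conjecture in general. It does give the conjecture on each polarized surface up to an additive constant independent of $p$: if $cA-K$ is nef, then $K+(p+7+c)A$ satisfies $N_p$ for all $p$. When $A-K$ is nef we obtain the conjectured bound itself.

\begin{theorem}\label{mukai}
Let $X$, $A$, $N$ and $p$ be as above. Suppose that $A^2\geq 2$ and that $A-K$ is nef. If $p=0$, exclude the case $A^2=2$, $A\equiv K$. Then $K+(p+4)A+N$ satisfies $N_p$.
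\end{theorem}

In particular Mukai's conjecture holds for the canonical polarization of every surface with $K$ ample and $K^2\geq 3$, that is, $mK$ satisfies $N_p$ for all $m\geq p+5$. No assumption on $|K|$ or on the irregularity is needed. The theorem also covers all polarizations on surfaces with $K\equiv 0$, since then $A^2$ is even.

Both theorems come from a single criterion. To state it we fix some notation. From now on $X$ is a smooth connected projective surface over $\CC$ and $K=K_X$. Line bundles on curves and surfaces are written additively, and $\equiv$ denotes numerical equivalence.

\begin{definition}
A line bundle $H$ on $X$ is {\bf $k$-very ample} if $H^0(X,H)\to H^0(\xi,H|_\xi)$ is surjective for every finite subscheme $\xi\subset X$ of length $k+1$.
\end{definition}

A line bundle with Property $N_p$ is $(p+1)$-very ample \cite{EGHP}. Our main theorem is a converse for adjoint bundles.

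\begin{theorem}\label{main}
Let $p\geq 0$, let $H$ be a $(p+1)$-very ample line bundle on $X$, and let $D$ be a nef and big line bundle such that
\begin{equation}\label{hyp}
H\cdot D\geq p+3\quad\mbox{and}\quad h^0(X,H)-h^0(X,H-D)\geq p+4.
\end{equation}
If $L=K+H+D$ is ample, then it satisfies $N_p$.
\end{theorem}

The hypothesis on $H$ can be checked numerically by the following extension of Reider's theorem, due to M. Beltrametti and A. J. Sommese.

\begin{theorem}[{\cite[Theorem 2.1]{BS}}]\label{BS}
Let $G$ be a nef line bundle on $X$ with $G^2\geq 4k+5$. If $K+G$ is not $k$-very ample, then there is an effective divisor $E$ with
$$G\cdot E-k-1\leq E^2<\tfrac12\, G\cdot E<k+1.$$
\end{theorem}

For a globally generated line bundle $L$ on a projective variety, put $V=H^0(L)$ and let $M_L$ be the kernel of the evaluation map $V\otimes\OO\to L$. For $a\geq 0$ we have the exact sequence
\begin{equation}\label{koszul}
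0\lra\wedge^{a+1}M_L\lra\wedge^{a+1}V\otimes\OO\lra(\wedge^aM_L)(L)\lra 0.
\end{equation}
It embeds $\Tor_a^S(R,\CC)_{a+q+1}$ in $H^1((\wedge^{a+1}M_L)(qL))$, which gives the following standard criterion.

\begin{lemma}[{\cite[Section 1]{EL1}}]\label{criterion}
Let $L$ be ample and globally generated. If $H^1(X,(\wedge^aM_L)(qL))=0$ for all $1\leq a\leq p+1$ and $q\geq 1$, then $L$ satisfies $N_p$.
\end{lemma}

To prove Theorem \ref{main} we show that the equation of a smooth curve $C\in|H|$ is a nonzerodivisor on $\bigoplus_{j\geq 0}H^1(X,(\wedge^aM_L)(qL+jH))$. This module has finite length, so it must be zero. The essential input on $C$ is a vanishing theorem for syzygies of weight one. Such theorems were proved for the gonality conjecture by Ein and Lazarsfeld \cite{EL2}, and in effective form by J. Rathmann \cite{Ra} and by W. Niu and J. Park \cite{NP}. We need the theorem of Niu and Park for the linear series cut out on $C$ by $|H|$, which can be incomplete when $X$ is irregular. We therefore prove it for arbitrary linear series in Section 2. The results on surfaces are proved in Section 3.

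\section{Vanishing of cohomology on symmetric products of a curve}

Let $C$ be a smooth connected projective curve of genus $g$ and let $C_n$ be the variety of effective divisors of degree $n$ on $C$. For $n\geq 1$, let $\sigma:C\times C_{n-1}\to C_n$ be the addition map, $\pi:C\times C_{n-1}\to C$ the projection and $Z=\{(x,\xi)\mid x\in\xi\}\subset C\times C_{n-1}$. For a line bundle $P$ on $C$ put
$$E_{n,P}=\sigma_*\pi^*P\quad\mbox{and}\quad \Lambda_{n,P}=\det E_{n,P}.$$
The fibre of $E_{n,P}$ at $\xi$ is $H^0(P|_\xi)$. We use the following standard facts; see \cite{EL2,NP}.
\begin{enumerate}
\item[(a)] We have $\Lambda_{n,P}=\Lambda_{n,\OO}\otimes T_P$, where $P\mapsto T_P$ is a homomorphism of Picard groups. For $y\in C$, the bundle $T_{\OO(y)}$ is that of the reduced divisor $\Delta_y=\{\xi\mid y\in\xi\}$. The canonical bundle of $C_n$ is $\Lambda_{n,K_C}$.
\item[(b)] We have $\sigma^*\Lambda_{n,P}=(P\boxtimes\Lambda_{n-1,P})(-Z)$. Its restriction to $\{x\}\times C_{n-1}$ is $\Lambda_{n-1,P-x}$.
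\item[(c)] The bundle $\Lambda_{n,P}$ is the alternating part of the direct image of $P^{\boxtimes n}$ under $C^n\to C_n$. Hence by the K\"unneth formula,
$$H^i(C_n,\Lambda_{n,P})=\wedge^{n-i}H^0(P)\otimes\Sym^iH^1(P).$$
\end{enumerate}

Let $B$ be a line bundle on $C$. We say that a subspace $W\subseteq H^0(B)$ {\bf separates $n$ points} if $W\to H^0(B|_\xi)$ is surjective for all $\xi\in C_n$. In this case the exact sequence
\begin{equation}\label{kernel}
0\lra M_{n,W}\lra W\otimes\OO_{C_n}\lra E_{n,B}\lra 0
\end{equation}
defines a vector bundle $M_{n,W}$. For every $x\in C$ the subspace $W(-x)=W\cap H^0(B-x)$ of $H^0(B-x)$ separates $n-1$ points, and the restriction of $\sigma^*M_{n,W}$ to $\{x\}\times C_{n-1}$ is $M_{n-1,W(-x)}$.

For $n=1$, the next result and its proof by evaluation at general points amount to Green's vanishing theorem \cite[Theorem 3.a.1]{Gr}.

\begin{proposition}\label{vanishing}
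Let $n\geq 1$ and suppose that $W\subseteq H^0(B)$ separates $n$ points. Let $P$ be a line bundle on $C$, and let $0\leq i<n$ and $j\geq 0$. If $h^0(P)<n-i+j$, then
$$H^i(C_n,M_{n,W}^{\otimes j}\otimes\Lambda_{n,P})=0.$$
\end{proposition}

\begin{proof}
We argue by induction on $j$, for all $n,i,B,W$ and $P$ at once. The case $j=0$ follows from (c). Let $j\geq 1$. For a general point $y\in C$ we have
\begin{equation}\label{drop}
h^0(P-y)<n-i+j-1.
\end{equation}
Indeed, if $h^0(P)>0$ then $h^0(P-y)=h^0(P)-1$, and otherwise the left side is zero while the right side is positive. Put $\G=M_{n,W}^{\otimes(j-1)}\otimes\Lambda_{n,P}$.

We first claim that $H^{i-1}(C_n,E_{n,B}\otimes\G)=0$. We may assume that $i\geq 1$, so that $n\geq 2$. As $\sigma$ is finite, this group is $H^{i-1}(C\times C_{n-1},\G')$, where $\G'=\pi^*B\otimes\sigma^*\G$. By (b), the restriction of $\G'$ to the fibre of $\pi$ over $x$ is
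$$\G'_x\simeq M_{n-1,W(-x)}^{\otimes(j-1)}\otimes\Lambda_{n-1,P-x}.$$
By induction, for $l\leq i-1$ we have $H^l(\G'_x)=0$ as soon as $h^0(P-x)<n-l+j-2$. If $l\leq i-2$, this holds for every $x$, since $n-l+j-2\geq n-i+j>h^0(P)$. If $l=i-1$, it holds for general $x$ by \eqref{drop}. Hence $R^l\pi_*\G'=0$ for $l\leq i-2$, and $R^{i-1}\pi_*\G'$ is a torsion sheaf. For every $x\in C$ there is an exact sequence
$$0=H^{i-2}(\G'_x)\lra (R^{i-1}\pi_*\G')(-x)\lra R^{i-1}\pi_*\G',$$
so this sheaf is also torsion free. It is therefore zero, and the claim follows from the Leray spectral sequence.

By the claim and \eqref{kernel}, the map
$$\phi:H^i(C_n,M_{n,W}\otimes\G)\lra W\otimes H^i(C_n,\G)$$
is injective. For $y\in C$ let $\ev_y:W\to B|_y\simeq\CC$ be the evaluation. The composite of $M_{n,W}\to W\otimes\OO_{C_n}$ with $\ev_y$ vanishes along $\Delta_y$, so it factors through $\OO_{C_n}(-\Delta_y)$. Thus, by (a), the map $(\ev_y\otimes 1)\circ\phi$ factors through
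$$H^i(C_n,\G(-\Delta_y))=H^i(C_n,M_{n,W}^{\otimes(j-1)}\otimes\Lambda_{n,P-y}).$$
For general $y$ this group is zero, by \eqref{drop} and induction. The evaluations at general points span $W^*$. Hence $\phi=0$, and so $H^i(C_n,M_{n,W}\otimes\G)=0$.
\end{proof}

Since we work in characteristic zero, $\wedge^jM_{n,W}$ is a direct summand of $M_{n,W}^{\otimes j}$, and Proposition \ref{vanishing} applies to it as well.

For $W=H^0(B)$ the following is the theorem of Niu and Park \cite{NP}. The translation to the symmetric product is due to C. Voisin \cite{Vo} and Ein and Lazarsfeld \cite{EL2}, and we use Serre duality as in \cite{Gr,NP}.

\begin{theorem}\label{weightone}
Let $n\geq 1$ and suppose that $W\subseteq H^0(B)$ separates $n$ points. Let $L$ be a globally generated line bundle on $C$ such that $h^0(K_C+B-L)<\dim W-n$. Then the map
$$\wedge^nH^0(L)\otimes W\lra H^0(C,(\wedge^{n-1}M_L)(L+B))$$
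induced by \eqref{koszul} is surjective.
\end{theorem}

\begin{proof}
For $x\in C$ we have $H^0(\Lambda_{n-1,L-x})=\wedge^{n-1}H^0(L-x)$, which is the fibre of $\wedge^{n-1}M_L$ at $x$. By (b) and base change, $\pi_*\sigma^*\Lambda_{n,L}=(\wedge^{n-1}M_L)(L)$ as subbundles of $\wedge^{n-1}H^0(L)\otimes L$. Therefore
$$H^0(C_n,E_{n,B}\otimes\Lambda_{n,L})=H^0(C,(\wedge^{n-1}M_L)(L+B)).$$
The element $v_1\wedge\dots\wedge v_n$ of $\wedge^nH^0(L)=H^0(\Lambda_{n,L})$ is the section $\det(v_k(x_l))$, and its expansion with respect to $x_1$ is the Koszul differential. So the map in the statement is the map on global sections obtained by tensoring the surjection in \eqref{kernel} with $\Lambda_{n,L}$. It suffices to show that $H^1(C_n,M_{n,W}\otimes\Lambda_{n,L})=0$.

Let $w=\dim W$. The bundle $M_{n,W}$ has rank $w-n\geq 1$ and determinant $\Lambda_{n,B}^{-1}$, so its dual is $\wedge^{w-n-1}M_{n,W}\otimes\Lambda_{n,B}$. By Serre duality and (a),
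$$H^1(C_n,M_{n,W}\otimes\Lambda_{n,L})^*\simeq H^{n-1}(C_n,\wedge^{w-n-1}M_{n,W}\otimes\Lambda_{n,K_C+B-L}).$$
This is zero by Proposition \ref{vanishing} with $i=n-1$ and $j=w-n-1$.
\end{proof}

We also need Green's theorem on curves of large degree \cite{Gr} in the following form.

\begin{lemma}\label{green}
Let $p\geq 0$ and let $L,P$ be line bundles on $C$ with $\deg L\geq 2g+1+p$. Then $H^1(C,(\wedge^aM_L)(L+P))=0$ in each of the following cases:
\begin{enumerate}
\item $0\leq a\leq p+1$ and $\deg P\geq 0$,
\item $0\leq a\leq p+2$ and $\deg P>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rank of $M_L$ is $r=\deg L-g\geq g+p+1$, and we may assume that $a\leq r$. The group in question is dual to $H^0(C,(\wedge^{r-a}M_L)(K_C-P))$. By Proposition \ref{vanishing} with $n=1$, it vanishes if $h^0(K_C-P)\leq r-a$. In case (1) we have $h^0(K_C-P)\leq g\leq r-a$. In case (2) we have $h^0(K_C-P)\leq\max\{g-1,0\}\leq r-a$.
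\end{proof}

\section{Syzygies of adjoint line bundles on surfaces}

\begin{proof}[Proof of Theorem \ref{main}]
The line bundle $H$ is very ample. Let $C\in|H|$ be a smooth curve; it is connected. Let $g$ be its genus and put $L_C=L|_C$, $B=H|_C$, $V=H^0(X,L)$ and $V_C=H^0(C,L_C)$. By adjunction $L_C=K_C+D|_C$, so \eqref{hyp} gives $\deg L_C\geq 2g+1+p$. By the Kawamata--Viehweg vanishing theorem $H^1(X,L-H)=H^1(X,K+D)=0$. Hence $V\to V_C$ is surjective and $L$ has no base point on $C$. By Bertini's theorem every point of $X$ lies on a smooth member of $|H|$. Thus $L$ is globally generated, and in particular nef.

Now fix $C$ and choose a splitting $V=U\oplus V_C$, where $U=\ker(V\to V_C)$. Then $M_L|_C=(U\otimes\OO_C)\oplus M_{L_C}$, so
\begin{equation}\label{split}
\wedge^aM_L|_C=\bigoplus_{b=0}^a\wedge^{a-b}U\otimes\wedge^bM_{L_C}.
\end{equation}
Consequently Lemma \ref{green} remains true with $M_L|_C$ in place of $M_{L_C}$.

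Let $W\subseteq H^0(C,B)$ be the image of $H^0(X,H)$. It has dimension $h^0(X,H)-1$, and it separates $n$ points for all $n\leq p+2$. We have $K_C+B-L_C=(H-D)|_C$. Since $H^0(X,-D)=H^1(X,-D)=0$, it follows from \eqref{hyp} that
\begin{equation}\label{count}
h^0(C,K_C+B-L_C)=h^0(X,H-D)<\dim W-(p+2).
\end{equation}

Fix $1\leq a\leq p+1$ and $q\geq 1$, and put $\F=(\wedge^aM_L)(qL)$. We claim that the restriction map
$$\rho_j:H^0(X,\F(jH))\lra H^0(C,\F(jH)|_C)$$
is surjective for all $j\geq 1$. There are three cases.

{\em Case 1: $q=1$ and $j=1$.} The sequence \eqref{koszul} gives a map $\wedge^{a+1}V\otimes H^0(X,H)\to H^0(X,\F(H))$. Hence the image of $\rho_1$ contains the image of
$$\wedge^{a+1}V\otimes W\lra H^0(C,(\wedge^aM_L|_C)(L_C+B)).$$
The elements of $U$ vanish on $C$. So this map is zero on $\wedge^{a+1}U\otimes W$, and in terms of \eqref{split} it is, up to signs, the direct sum of the maps
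$$\wedge^{a-b}U\otimes\wedge^{b+1}V_C\otimes W\lra\wedge^{a-b}U\otimes H^0(C,(\wedge^bM_{L_C})(L_C+B)),\quad 0\leq b\leq a,$$
on the remaining summands. Each of these is surjective by \eqref{count} and Theorem \ref{weightone} with $n=b+1\leq p+2$.

{\em Case 2: $q=1$ and $j\geq 2$.} We use induction on $j$. As $W$ is base point free, it contains two sections without a common zero. They give an exact sequence
$$0\lra\F((j-2)H)|_C\lra\F((j-1)H)|_C^{\oplus 2}\lra\F(jH)|_C\lra 0.$$
The first term has no $H^1$ by Lemma \ref{green}(1). Hence
$$H^0(C,\F(jH)|_C)=W\cdot H^0(C,\F((j-1)H)|_C).$$
The elements of $W$ lift to $X$ and $\rho_{j-1}$ is surjective. So $\rho_j$ is surjective.

{\em Case 3: $q\geq 2$.} Put $Q=(q-1)L+jH$, so that $\F(jH)=(\wedge^aM_L)(L+Q)$. Since $\deg (Q-L)|_C>0$ and $a+1\leq p+2$, Lemma \ref{green}(2) gives $H^1(C,(\wedge^{a+1}M_L)(Q)|_C)=0$. By \eqref{koszul}, the map
$$\wedge^{a+1}V\otimes H^0(C,Q|_C)\lra H^0(C,\F(jH)|_C)$$
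is surjective. The line bundle $Q-H-K=jH+D+(q-2)L$ is ample, so $H^1(X,Q-H)=0$ and every section of $Q|_C$ lifts to $X$. Therefore $\rho_j$ is surjective. This proves the claim.

By the claim and the exact sequences
$$0\lra\F((j-1)H)\lra\F(jH)\lra\F(jH)|_C\lra 0,$$
the maps $H^1(X,\F((j-1)H))\to H^1(X,\F(jH))$ are injective for all $j\geq 1$. By Serre's vanishing theorem $H^1(X,\F(jH))=0$ for all large $j$. Hence $H^1(X,\F)=0$, and $L$ satisfies $N_p$ by Lemma \ref{criterion}.
\end{proof}

Next we record the cases of Theorem \ref{BS} that we use. The first two are well known.

\begin{lemma}\label{veryample}
Let $A$ be ample, $N$ nef and $k\geq 1$. The following line bundles are $k$-very ample:
\begin{enumerate}
\item $K+(k+3)A+N$,
\item $K+(k+2)A+N$, if $A^2\geq 2$,
\item $(k+2)A+N$, if $A^2\geq 2$ and $A-K$ is nef, unless $k=1$, $A^2=2$ and $A\equiv K$.
\end{enumerate}
\end{lemma}

\begin{proof}
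Each of these has the form $K+G$ with $G=sA+N'$ and $N'$ nef. In (1) and (2) we take $N'=N$ and $s=k+3$, $s=k+2$ respectively. In (3) we take $N'=A-K+N$ and $s=k+1$.

We have $G^2\geq s^2A^2+2sA\cdot N'$. This is at least $4k+5$ in (1) and (2), and in (3) when $k\geq 2$. In (3) with $k=1$ it is at least $12$ unless $A^2=2$ and $A\cdot(A-K)=0$. Since $A-K$ is nef, the last equality forces $A\equiv K$ by the Hodge index theorem, and this is the excluded case.

Suppose that $K+G$ is not $k$-very ample and let $E$ be as in Theorem \ref{BS}. Then $E\neq 0$ and $sA\cdot E\leq G\cdot E<2k+2\leq 2s$, so $A\cdot E=1$. By the Hodge index theorem $A^2E^2\leq 1$, whereas
$$E^2\geq s-k-1+N'\cdot E.$$
This is impossible in (1) and (2). In (3) it forces $E^2=0$ and $N'\cdot E=0$, whence $K\cdot E=A\cdot E=1$. This is again impossible, as $E^2+K\cdot E$ is even.
\end{proof}

We shall apply Theorem \ref{main} with $D=A$. If $H-A-K$ is ample, then Kodaira's vanishing theorem and the Riemann--Roch theorem give
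\begin{equation}\label{RR}
\delta:=h^0(X,H)-h^0(X,H-A)=H\cdot A-\tfrac12(A^2+K\cdot A),
\end{equation}
whether or not $A$ has a section. By Mori's cone theorem and his description of extremal rays on surfaces \cite{Mo}, the line bundle $K+3A$ is nef, and $K+2A$ is nef unless $(X,A)=(\PP^2,\OO(1))$.

\begin{proof}[Proof of Theorem \ref{twoK}]
Let $t=p+7$, $p+5$ or $p+4$ in cases (1), (2) and (3) respectively. Put $H=K+(t-1)A+N$ and $L=K+H+A=2K+tA+N$. By Lemma \ref{veryample}(1),(2), the bundle $H$ is $(p+1)$-very ample, and \eqref{RR} applies. By Theorem \ref{main} it remains to check that $L$ is ample, that $H\cdot A\geq p+3$ and that $\delta\geq p+4$. We have
$$H\cdot A=K\cdot A+(t-1)A^2+N\cdot A,\qquad \delta=\tfrac12K\cdot A+(t-\tfrac32)A^2+N\cdot A.$$

(1) The bundle $L=2(K+3A)+(p+1)A+N$ is ample. As $K\cdot A\geq-3A^2$, we get $H\cdot A\geq(p+3)A^2$ and $\delta\geq(p+4)A^2$.

(2) Here $K+2A$ is nef, so $L=2(K+2A)+(p+1)A+N$ is ample. As $K\cdot A\geq 1$, we get $H\cdot A\geq p+5$ and $\delta\geq p+4$.

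(3) Again $K+2A$ is nef. So $L=2(K+2A)+pA+N$ is ample if $p\geq 1$, and it is ample by assumption if $p=0$. Put $e=(K+2A+N)\cdot A\geq 0$. Since $A^2\geq 2$,
$$H\cdot A\geq 2p+2+e\quad\mbox{and}\quad\delta\geq 2p+3+\tfrac12e.$$
This suffices if $p\geq 1$. If $p=0$, then $2e\geq L\cdot A>0$, so the integers $H\cdot A$ and $\delta$ are at least $3$ and $4$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mukai}]
Put $H=(p+3)A+N$. It is $(p+1)$-very ample by Lemma \ref{veryample}(3). The bundles $L=K+H+A=(K+3A)+(p+1)A+N$ and $H-A-K=(p+1)A+(A-K)+N$ are ample. Clearly $H\cdot A\geq p+3$. Since $K\cdot A\leq A^2$, formula \eqref{RR} gives $\delta\geq(p+2)A^2\geq p+4$. Now apply Theorem \ref{main} with $D=A$.
\end{proof}

The following examples indicate how close the bounds are to being optimal.

\begin{example}
Let $X=\PP^2$ and $A=\OO(1)$. Then $2K+6A$ is trivial, so the constant $7$ in Theorem \ref{twoK}(1) cannot be lowered for $p=0$.
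\end{example}

\begin{example}
Let $X=E\times E$ for an elliptic curve $E$, and let $A$ be the sum of one fibre of each projection. Then $K=0$ and $A^2=2$. For $t\leq p+2$ the restriction of $tA$ to a fibre has degree at most $p+2$, so $tA$ is not $(p+1)$-very ample and does not satisfy $N_p$. Hence the coefficient of $p$ in Theorems \ref{twoK}(1),(3) and \ref{mukai} is the best possible, and $p+4$ cannot be replaced by $p+2$ in the last two statements.
\end{example}

\begin{example}
Let $K$ be ample and take $A=K$. Theorem \ref{mukai} gives the conjectured range $m\geq p+5$ for Property $N_p$ of $mK$ if $K^2\geq 3$, or if $K^2=2$ and $p\geq 1$. In the remaining cases Theorem \ref{twoK} gives $m\geq 6$ if $K^2=2$ and $p=0$, and $m\geq p+7$ if $K^2=1$.
\end{example}

\end{document}
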